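\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fact}{Fact}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\one}{\mathbf{1}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
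\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cY{\mathcal Y}
\def\fX{\mathfrak X}\def\fU{\mathfrak U}\def\fB{\mathfrak B}\def\fM{\mathfrak M}
\def\FF{\mathbb F}\def\GG{\mathbb G}\def\NN{\mathbb N}\def\PP{\mathbb P}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\GL{\mathrm{GL}}\def\DM{\mathrm{DM}}\def\CH{\mathrm{CH}}\def\sgn{\mathrm{sgn}}

\title[A product formula for Voevodsky motives]{A product formula for the Voevodsky motives of spaces of sections and stacks of maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define Euler products in Voevodsky's category of motives with rational coefficients. We prove that they compute, in an explicit range, the motive of the space of sections of a vector bundle on a smooth projective variety which avoid a closed subset of large enough codimension. Using matrix divisors, we deduce an Atiyah--Bott formula for maps of sufficiently positive degree from a curve to a quotient of a representation by a product of general linear groups. This extends the formula for the motive of the stack of vector bundles to targets such as toric varieties and quiver moduli spaces. We also compute the stable motive and the stable higher Chow groups of the space of smooth hypersurfaces in any smooth projective variety.
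\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety of positive dimension over a perfect field $k$. Many moduli spaces attached to $X$ parametrise sections of a smooth morphism $Y\ra X$. Vector bundles are sections of $X\times B\GL_n$, maps to a fixed variety are sections of a trivial fibration, and a smooth hypersurface gives a nowhere vanishing section of a jet bundle. One expects the invariants of such a space to be products, over the points $x\in X$, of invariants of the fibres $Y_x$. In this paper, we prove product formulae of this kind for Voevodsky motives.

We first recall what is known. For a curve $C$ over a finite field, Harder \cite{Harder} expressed the mass of the stack $\Bun_{n,d}$ of rank $n$, degree $d$ vector bundles in terms of zeta values, and over the complex numbers Atiyah and Bott \cite{AB} computed its cohomology. Gaitsgory and Lurie \cite{GL,Gaitsgory} explained such results, for principal $G$-bundles, by writing the $\ell$-adic cochains of $\Bun_G$ as a continuous tensor product over $C$ of the cochains of $BG$. Hoskins and Pepin Lehalleur defined the motive of $\Bun_{n,d}$ and conjectured a formula for it in \cite{HPL}, and they proved this formula with rational coefficients in \cite{HPL2}. For maps of large degree to projective spaces, Grassmannians and toric varieties, there are topological results of Segal \cite{Segal}, Kirwan \cite{Kirwan} and Guest \cite{Guest}, and Bourqui \cite{Bourqui} obtained Euler products in the Grothendieck ring in the toric case.

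For hypersurfaces, Poonen \cite{Poonen} showed that over a finite field the density of the smooth ones is an inverse zeta value. Vakil and Wood \cite{VW} proved the analogue in the Grothendieck ring of varieties, and Bilu and Howe \cite{BH} allowed general conditions on Taylor expansions. The stable cohomology was computed by Tommasi \cite{Tommasi} for projective spaces, by Aumonier \cite{Aumonier} for complex varieties, as a consequence of a general h-principle, and by Das and Howe \cite{DH} in all characteristics. These results determine Euler characteristics or realisations of motives. They do not determine the motives themselves, or their motivic cohomology. At the level of motives, stabilisation was known in special cases, such as configuration spaces of the affine line \cite{Horel}.

Let $\DM(k)$ be the category of motives over $k$ with rational coefficients. For a smooth scheme or stack $U$, the dual motive $h(U):=M(U)^\vee$ is a commutative algebra in $\DM(k)$. Similarly, a smooth morphism $Y\ra X$ defines a commutative algebra $h_X(Y)$ over $X$. In \S\ref{sec euler}, we attach to any commutative algebra $\cA$ over $X$ its \emph{Euler product} $\int_X\cA$, a commutative algebra in $\DM(k)$ characterised by a universal property as in \cite{Gaitsgory}. It can be computed from a presentation of $\cA$, since $\int_X$ preserves colimits and $\int_X\Sym(F)\simeq\Sym(M(X)\otimes F)$ for $F\in\DM(k)$.

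We call a morphism in $\DM(k)$ an \emph{$N$-equivalence} if its cone has dimension at most $-N$ (Definition~\ref{def equiv}). Such a morphism induces isomorphisms on all higher Chow groups of codimension less than $N$. Our first main result is the following.

\begin{thm}\label{intro product}
Let $J$ be a vector bundle on $X$ and $T\subset J$ a closed subset of codimension at least $\dim X+e$, where $e\geq1$. Let $V\subset H^0(X,J)$ be a subspace which surjects onto the sum of the fibres of $J$ at any $N$ distinct geometric points, and let $U\subset V$ be the open subscheme of sections which avoid $T$. Then the morphism of algebras
\[ \int_X h_X(J-T)\lra h(U) \]
induced by evaluation is an $eN$-equivalence.
\end{thm}

The subset $T$ is otherwise arbitrary. Taking for $J$ a jet bundle, we obtain a version for rational motives, in every characteristic, of the h-principle of \cite{Aumonier}. We prove the theorem in families (Theorem~\ref{thm product}), which allows us to apply it over stacks of bundles.

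Let $C$ be a smooth projective geometrically connected curve of genus $g$. Let $W$ be any representation of $G=\GL_{n_1}\times\cdots\times\GL_{n_s}$, let $W^\circ\subset W$ be an invariant open subset whose complement has codimension at least $2$, and put $\cY:=[W^\circ/G]$. A map $C\ra\cY$ has underlying vector bundles $E_1,\dots,E_s$, whose degrees $\beta=(d_1,\dots,d_s)$ we call the degree of the map. Let $m(\beta)$ be the least value of a weight of $W$ on the central rational cocharacter $(d_1/n_1,\dots,d_s/n_s)$. We write $\Map_\beta^{\leq t}(C,\cY)$ for the open substack of maps of degree $\beta$ with $\mu_{\max}(E_a)-\mu_{\min}(E_a)\leq t$ for all $a$. On the other side, fixing the degree gives a quotient $(\int_Ch(\cY))_\beta$ of the Euler product (Definition~\ref{def beta}).

\begin{thm}\label{intro maps}
Let $n:=\max_an_a$. There is a constant $\gamma$, depending only on $G$, $W$ and $g$, such that for all integers $t>n^2$ and all $\beta$ with $m(\beta)\geq\gamma t$, the stack $\Map_\beta^{\leq t}(C,\cY)$ is smooth and irreducible and the morphism of algebras
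\[ \Big(\int_Ch(\cY)\Big)_\beta\lra h\big(\Map_\beta^{\leq t}(C,\cY)\big) \]
is a $(t-n^2)$-equivalence.
\end{thm}

The case $W=0$ gives the formula for $\Bun_{n,d}$. Other targets include toric varieties, weighted projective stacks, Grassmannians and moduli of quiver representations (\S\ref{sec targets}). For these, the theorem is a form in $\DM(k)$ of the principle that the number of curves of large degree is governed by a product of local densities.

For smooth hypersurfaces, the Euler product has a closed form.

\begin{thm}\label{intro bertini}
Let $L$ be a very ample line bundle on $X$ and let $U_d\subset H^0(X,L^{d})$ be the open subscheme of sections which are transverse to the zero section. For $d\geq1$, there is a $\lfloor\frac{d+1}{2}\rfloor$-equivalence of algebras
\[ \Sym\big(h(X)(-1)[-1]\big)\lra h(U_d). \]
In particular, for all $i$ and all $j\leq\frac{d-1}{2}$, we have
\[ \CH^j(U_d,i)_\QQ\simeq\bigoplus_{n=0}^{j}\CH^{j-n}(X^n,i-n)_\QQ^{\sgn}, \]
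where $\sgn$ denotes the part on which the symmetric group $\Sigma_n$ acts by the sign character.
\end{thm}

The proof of Theorem~\ref{intro product} draws on two existing ideas. The first is truncated inclusion--exclusion, which goes back to Vassiliev and is used in \cite{Tommasi,VW,DH}. The second is the relation between commutative factorisation algebras and configuration spaces \cite{Gaitsgory,Ho,RW}. We combine them by forming Euler products \emph{over the space $V$ of all sections}. The inclusion--exclusion resolution of $U$ is then itself an Euler product, so it is multiplicative and receives a filtered map from $\int_Xh_X(J-T)$. This identifies the motive together with all its extension data, and no spectral sequence has to degenerate.

Our results have two limitations. We use rational coefficients throughout, so we do not address the integral form of the conjecture in \cite{HPL}. Moreover, Theorem~\ref{intro maps} only concerns degrees on which all weights of $W$ are positive and, unless $G$ is a torus, an open part of one component of the stack of maps.

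The paper is organised as follows. In \S\ref{sec motives}, we collect the properties of motives that we need and construct Euler products. In \S\ref{sec product}, we prove Theorem~\ref{intro product}, and in \S\ref{sec maps}, we prove Theorem~\ref{intro maps}. In \S\ref{sec conseq}, we deduce Theorem~\ref{intro bertini}, give examples and compare our formulae with earlier ones.\\

\noindent\textbf{Notation and conventions.} Unless stated otherwise, schemes are separated and of finite type over $k$. Categories of motives are stable symmetric monoidal $\infty$-categories, and an \emph{algebra} is a commutative algebra in the sense of \cite{HA}. We write $\Sym$ for the free algebra functor, $\bar\cA$ for the cone of the unit $\one\ra\cA$ of an algebra, and $F\{n\}:=F(n)[2n]$. A functor is \emph{continuous} if it preserves colimits. We write $X^{(n)}$ for the $n$-th symmetric power of $X$ and $\Conf_n\subset X^n$ for the open subscheme of tuples of distinct points.

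\section{Motives and Euler products}\label{sec motives}

\subsection{The dimensional filtration and motives of stacks}

As in \cite{Totaro} and \cite[\S2.3]{HPL}, let $\DM_m\subset\DM(k)$ be the localising subcategory generated by the motives $M^c(Z)(n)$ with $\dim Z+n\leq m$. We have $\DM_m\otimes\DM_{m'}\subset\DM_{m+m'}$.

\begin{defn}\label{def equiv}
A morphism in $\DM(k)$ is an \emph{$N$-equivalence} if its cone lies in $\DM_{-N}$.
\end{defn}

These morphisms satisfy the two-out-of-three property. The higher Chow groups $\CH_a(Z,*)$ vanish for $a>\dim Z$, so an $N$-equivalence induces bijections on $\Hom(\QQ(-j)[i],-)$ for all $i$ and all $j<N$.

For a smooth scheme $S$ of pure dimension, we have $h(S)=M(S)^\vee\simeq M^c(S)\{-\dim S\}\in\DM_0$. For a smooth algebraic stack $\fX$, we let $h(\fX)$ be the limit of the algebras $h(S)$ over all smooth schemes $S$ mapping to $\fX$. For exhaustive stacks, this is the dual of the motive defined in \cite{HPL}, by \cite[Appendix A]{HPL}. Homotopy invariance, the projective bundle formula, Thom isomorphisms and Gysin triangles extend to smooth stacks by descent.

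In the next two lemmas, $G=\prod_a\GL_{n_a}$ and $Q$ is a smooth $G$-scheme.

\begin{lemma}\label{lemma BG}\
\begin{enumerate}[label={\upshape(\roman*)}]
\item The Chern classes define an isomorphism $\Sym\big(\bigoplus_a\bigoplus_{i=1}^{n_a}\QQ\{-i\}\big)\simeq h(BG)$.
\item The natural map $h([Q/G])\otimes_{h(BG)}\QQ\ra h(Q)$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Approximating $BG$ by products of Grassmannians gives $h(BG)\simeq\prod_j\CH^j(BG)_\QQ\otimes\QQ\{-j\}$. This product is a direct sum by \cite[Corollary 2.12]{HPL}, and $\CH^*(BG)$ is the polynomial ring on the Chern classes. This proves (i).

For (ii), consider a smooth morphism $\fX'\ra\fX$ of smooth stacks and the property that
\[ h(\fU)\otimes_{h(\fX)}h(\fX')\simeq h(\fU\times_\fX\fX') \]
for every smooth stack $\fU$ mapping to $\fX$. This property is stable under composition. It holds for affine bundles by homotopy invariance. It also holds for the complement of the zero section in a vector bundle: the fibre of $h(\fX)\ra h(\fX')$ is then the free $h(\fX)$-module on the Thom class, which is compatible with pullback. By choosing frames one vector at a time, we see that $\Spec k\ra BG$ is a composite of morphisms of these two types.
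\end{proof}

\begin{lemma}\label{lemma codim}
If $\fU\subset\fX=[Q/G]$ is open and its complement has codimension at least $c$, then $h(\fX)\ra h(\fU)$ is a $c$-equivalence.
\end{lemma}
\begin{proof}
By the projective bundle formula and homotopy invariance, the cone is a direct summand of the corresponding cone for the diagonal torus $H\subset G$. By the generic slice theorem \cite[Proposition 4.10]{Thomason}, the complement of $\fU$ in $Q$ has a finite stratification by smooth $H$-schemes of the form $Q'\times H/D$, where $D\subset H$ is a subgroup scheme and $H$ acts trivially on $Q'$. The Gysin triangles express the cone for $H$ as a finite extension of shifts of motives $h(Q')\otimes h(BD)\{-c'\}$ with $c'\geq c$. Finally, $BD\ra BH$ is a composite of $\GG_m$-torsors, so $h(BD)\in\DM_0$ by Lemma~\ref{lemma BG}(i) and the Gysin triangles.
\end{proof}

\subsection{Properties of relative motives}

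For a scheme $S$, let $\DM_c(S)$ be the category of constructible motives over $S$ with rational coefficients \cite{CD}. For the $\infty$-categorical form of the six operations, see \cite[Appendix A]{RS}. The motive $M_S(Y)$ of a smooth $S$-scheme is a coalgebra and commutes with arbitrary base change. To turn it into an algebra without losing this property, we pass to the opposite category and set
\[ \cC(S):=\mathrm{Ind}\big(\DM_c(S)^{\mathrm{op}}\big). \]
This is a presentable symmetric monoidal category. Duality identifies $\cC(\Spec k)$ with $\DM(k)$, and we define Tate twists in $\cC(S)$ by pulling back those of $\DM(k)$. The functors $f^*$ and $f_!$ preserve constructible motives, and so induce continuous functors between the categories $\cC(S)$. The standard properties of motives then take the following form, in which the usual arrows and adjunctions are reversed.
\begin{itemize}
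\item (Base change): $f^*$ is symmetric monoidal, and $f_!$ satisfies base change, the projection formula and the K\"unneth formula. For $f:Z\ra\Spec k$, we have $f_!\one=M^c(Z)$.
\item (Proper maps): if $f$ is proper, then $f_!$ is left adjoint to $f^*$.
\item (Smooth maps): if $f$ is smooth of relative dimension $d$, then $f_+:=f_!\{-d\}$ is right adjoint to $f^*$. It commutes with base change and with proper pushforward.
\item (Homotopy invariance): if $f$ is an affine bundle, then $F\simeq f_+f^*F$.
\item (Localisation): for a closed immersion $i$ with open complement $j$, there is a distinguished triangle $i_!i^*F\ra F\ra j_!j^*F\stackrel{+}{\ra}$.
\item (Transfers): pullback along a finite universal homeomorphism is an equivalence. If $f$ is a composite of such maps and of finite \'etale surjections, then $F$ is a direct summand of $f_!f^*F$.
\end{itemize}
For a smooth morphism $p:Y\ra S$, we put $h_S(Y):=p_+\one$. This algebra in $\cC(S)$ is contravariant in $Y$ and commutes with arbitrary base change in $S$.

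\subsection{Euler products}\label{sec euler}

Let $\pi:X\times S\ra S$ be the projection. As $\pi$ is proper, the continuous functor $\pi^*$ also preserves limits. Hence the induced functor on algebras has a left adjoint.

\begin{defn}
The \emph{Euler product} $\int_X$ is the left adjoint of the functor $\pi^*$ from algebras in $\cC(S)$ to algebras in $\cC(X\times S)$. For an algebra $\cA$ in $\cC(S)$, we abbreviate $\int_X\pi^*\cA$ to $\int_X\cA$.
\end{defn}

The functor $\int_X$ preserves colimits of algebras, and in particular relative tensor products. By composing adjoints, we have
\begin{equation}\label{eq free}
\int_X\Sym(F)\simeq\Sym(\pi_!F),\qquad\text{and}\qquad\pi_!\pi^*F'\simeq M(X)\otimes F'.
\end{equation}
Every algebra is a colimit of free algebras. Hence $\int_X$ commutes with base change in $S$, because $\pi_!$ does.

Let $U$ be smooth over $S$ and let $X\times U\ra Y$ be a morphism of smooth $X\times S$-schemes. The induced map $h_{X\times S}(Y)\ra\pi^*h_S(U)$ corresponds to a morphism of algebras $\int_Xh_{X\times S}(Y)\ra h_S(U)$, which we call the \emph{comparison morphism}. In the same way, a morphism of smooth stacks $X\times\fX\ra\cY$ gives $h(\cY)\ra h(X\times\fX)\simeq\pi_+\pi^*h(\fX)$, and so a comparison morphism $\int_Xh(\cY)\ra h(\fX)$.

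The next proposition expands the Euler product as a sum over reduced zero-cycles. Its last part expresses the fact that a product vanishes when one of its factors does. The argument for (ii) is adapted from the construction of commutative factorisation algebras in \cite{Gaitsgory,Ho}. We write $\sigma:X^{(n)}\times S\ra S$ and $c:\Conf_n\times S\ra S$ for the projections.

\begin{prop}\label{prop expansion}
Let $\cA$ be an algebra in $\cC(X\times S)$. There are a filtration
\[ \one=E_0(\cA)\ra E_1(\cA)\ra\cdots\quad\text{with}\quad\colim_nE_n(\cA)\simeq\int_X\cA \]
and objects $\Phi_n(\cA)\in\cC(X^{(n)}\times S)$ with the following properties. The objects and isomorphisms are functorial in $\cA$ and compatible with base change in $S$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item We have $\gr_nE(\cA)\simeq\sigma_!\Phi_n(\cA)$.
\item The restriction of $\Phi_n(\cA)$ to the locus of non-reduced cycles is zero, and its pullback to $\Conf_n\times S$ is $\bar\cA^{\boxtimes n}$. In particular, $\gr_nE(\cA)$ is a direct summand of $c_!(\bar\cA^{\boxtimes n})$.
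\item If $x^*\cA=0$ for some section $x:S\ra X\times S$, then all the maps $E_{n-1}(\cA)\ra E_n(\cA)$ are zero.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The filtration.} We give $\NN$-filtered and $\NN$-graded objects the Day convolution product. The definition of $\int_X$ and formula \eqref{eq free} apply equally to filtered and to graded algebras. The functors $\gr$ and $\colim$ are continuous and symmetric monoidal, and they commute with $\pi^*$ and $\pi_!$. By reduction to free algebras, they commute with $\int_X$.

The symmetric monoidal functor $F_\bullet\mapsto F_0$ has the right adjoint $\delta(F)=(F\ra0\ra0\ra\cdots)$. Let $\cA^\sharp$ be the fibre product, over $\delta(\cA)$, of $\delta(\one)$ and the constant filtered algebra $\cA$. It is a filtered algebra with underlying object $\one\ra\cA=\cA=\cdots$. We define $E(\cA):=\int_X\cA^\sharp$. Its colimit is $\int_X\cA$, and its associated graded algebra is $\int_X\gr\cA^\sharp$. Note that $\gr\cA^\sharp$ is $\one$ in weight $0$, is $\bar\cA$ in weight $1$, and is zero in higher weights.

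\emph{Proof of (iii).} Restricting the unit $\cA^\sharp\ra\pi^*E(\cA)$ along $x$ gives a morphism of filtered algebras $\delta(\one)=0^\sharp\ra E(\cA)$. Hence $E(\cA)$ is a retract of $\delta(\one)\otimes E(\cA)$. The transition maps of a filtered object $F$ are the components of $\tau\otimes F$, where $\tau$ is the natural map from $(0\ra\one=\one=\cdots)$ to the unit. The map $\tau\otimes\delta(\one)$ is zero by adjunction, as its source vanishes in level $0$. Therefore $\tau\otimes E(\cA)$ is zero.

\emph{Proof of (i).} Let $A$ be a commutative monoid over $S$ which is a countable disjoint union of schemes and whose addition map is finite. The product $\cC(A)$ of the categories attached to these schemes is symmetric monoidal under the convolution $\mathrm{add}_!(F\boxtimes F')$. Base change in $S$ is symmetric monoidal, and so is $u_!$ for a proper homomorphism $u:A\ra A'$. The right adjoint $u^*$ is then lax symmetric monoidal. Suppose that, on geometric points, $u$ is injective and a sum lies in its image only if both terms do. Then the squares formed by $u$ with the addition maps and with the zero sections are cartesian up to finite universal homeomorphisms, so $u^*$ is symmetric monoidal by base change.

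We apply this to the monoid $X^{(\bullet)}=\coprod_nX^{(n)}$. Over $\Conf_r\times S$, with its tautological points $x_1,\dots,x_r$, the homomorphism $\NN^r\ra X^{(\bullet)}$ given by $(n_i)\mapsto\sum n_ix_i$ satisfies the above condition. Pullback thus defines a continuous symmetric monoidal functor
\[ \rho_r:\cC(X^{(\bullet)}\times S)\lra\cC(\Conf_r\times S)^{\NN^r}. \]
In weight $n$, the functor $\rho_1$ is pullback along the proper map $\Delta:X\ra X^{(n)}$, $x\mapsto nx$, so it has a left adjoint $\Delta_!$. Hence it also has a left adjoint $\Fact$ on algebras, with $\Fact(\Sym F)\simeq\Sym(\Delta_!F)$. As before, $\Fact$ commutes with base change in $S$. Since $\rho_1\sigma^*\simeq\pi^*$ and $\sigma_!$ is symmetric monoidal, we have $\int_X\simeq\sigma_!\Fact$ on graded algebras. We define $\Phi_n(\cA)$ to be the component of $\Fact(\gr\cA^\sharp)$ on $X^{(n)}\times S$, and (i) follows.

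\emph{Proof of (ii).} Let $\cR$ be a graded algebra on $X\times S$ with $\cR_0=\one$. The restriction of $\rho_r$ to the $i$-th axis of $\NN^r$ is $x_i^*\rho_1$. So the unit $\cR\ra\rho_1\Fact(\cR)$ gives a morphism of algebras $x_i^*\cR\ra\rho_r\Fact(\cR)$, with the source placed on the $i$-th axis. We claim that the coproduct of these morphisms,
\begin{equation}\label{eq factor}
\bigotimes_{i=1}^rx_i^*\cR\lra\rho_r\Fact(\cR),
\end{equation}
is an isomorphism. Both sides preserve colimits of algebras, and the bar resolution writes $\cR$ as a colimit of free algebras $\Sym F$ with $F$ in positive weights. For such an $F$, base change gives $\rho_r\Delta_!F\simeq\bigoplus_ix_i^*F$, because $\sum n_ix_i$ has the form $nx$ with $n>0$ exactly when a single $n_i$ is non-zero. Both sides of \eqref{eq factor} are then free on $\bigoplus_ix_i^*F$, and the map is the identity on generators. This proves the claim.

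For positive $n_1,\dots,n_r$ with sum $n$, the map $\Conf_r\ra X^{(n)}$ has as its image the locus of cycles with these multiplicities. As a map to this locus, it is a finite \'etale cover followed by a finite universal homeomorphism, and these loci stratify $X^{(n)}$. For $\cR=\gr\cA^\sharp$, the pullback of $\Phi_n(\cA)$ to $\Conf_r\times S$ is $\boxtimes_i\cR_{n_i}$ by \eqref{eq factor}. This is zero if some $n_i\geq2$, and is $\bar\cA^{\boxtimes n}$ otherwise. We conclude by localisation and transfers.
\end{proof}

\section{The motive of a space of sections}\label{sec product}

Let $b:B\ra\Spec k$ be a smooth scheme of pure dimension. Throughout this section, we fix
\begin{itemize}
\item a vector bundle $p:J\ra X\times B$ of rank $r$,
\item a closed subset $T\subset J$ whose fibres over $B$ have dimension at most $r-e$, where $e\geq1$,
\item a vector bundle $q:V\ra B$ and a morphism $\ev:X\times V\ra J$ of vector bundles on $X\times B$.
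\end{itemize}
We also write $q$ for its base changes. We say that $V$ is \emph{$N$-spanning} if, over every geometric point of $B$, the map $V\ra\bigoplus_{i=1}^nJ_{x_i}$ is surjective for all $n\leq N$ and all distinct points $x_1,\dots,x_n$ of $X$. Put $Z:=\ev^{-1}(T)$. Its image in $V$ is closed, as $X$ is proper, and we let $u:U\hookrightarrow V$ be the open complement. Evaluation restricts to a morphism $X\times U\ra J-T$.

Theorem~\ref{intro product} is the case $B=\Spec k$ of the following result.

\begin{thm}\label{thm product}
If $V$ is $N$-spanning with $N\geq1$, then the comparison morphism
\[ b_+\int_Xh_{X\times B}(J-T)\lra h(U) \]
is an $eN$-equivalence.
\end{thm}

\begin{proof}
Let $\cK:=h_J(J-T)$, and consider the algebras
\[ \cA:=p_+\cK=h_{X\times B}(J-T)\ \text{ on }X\times B,\qquad\cB:=\ev^*\cK\ \text{ on }X\times V. \]
By localisation, $\bar\cK$ is the pushforward of $\one[1]$ from $T$, and $\bar\cB$ is the pushforward of $\one[1]$ from $Z$. By homotopy invariance, $\bar\cA\simeq p_+\bar\cK$. The algebra $\cB$ is zero on $Z$ and is the unit on $X\times U$; in particular, $u^*E_n(\cB)\simeq\one$ for all $n$.

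Pulling back the counit $p^*p_+\cK\ra\cK$ along $\ev$ gives a morphism $q^*\cA\ra\cB$. By functoriality and adjunction, we obtain morphisms
\begin{equation}\label{eq chain}
E_n(\cA)\stackrel{\phi_n}{\lra}q_+E_n(\cB)\stackrel{\psi_n}{\lra}q_+u_+u^*E_n(\cB)=h_B(U),
\end{equation}
whose composite is the restriction of the comparison morphism to $E_n(\cA)$.

Let $T^{[n]}$ be the open subset of the $n$-fold fibre product of $T$ over $B$ on which the $n$ images in $X$ are distinct. Then
\begin{equation}\label{eq dim}
\dim T^{[n]}\leq\dim B+n(r-e).
\end{equation}
By Proposition~\ref{prop expansion}(ii), the motive $b_+\gr_nE(\cA)$ is a direct summand of
\[ b_+c_!(\bar\cA^{\boxtimes n})\simeq M^c(T^{[n]})\{-nr-\dim B\}[n]\in\DM_{-en}. \]
As $b_+$ is continuous, $b_+E_{N-1}(\cA)\ra b_+\int_X\cA$ is therefore an $eN$-equivalence. By Lemmas~\ref{lemma main term} and~\ref{lemma tail} below, $\phi_{N-1}$ is an isomorphism and $b_+\psi_{N-1}$ is an $eN$-equivalence. The theorem follows by the two-out-of-three property.
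\end{proof}

We now prove the two lemmas, keeping the notation of this proof. The first says that conditions at a small number of distinct points are independent.

\begin{lemma}\label{lemma main term}
The morphism $\phi_n$ in \eqref{eq chain} is an isomorphism for $n\leq N$.
\end{lemma}
\begin{proof}
It suffices to consider the graded pieces. Since $q_+$ commutes with $\sigma_!$, it is enough by Proposition~\ref{prop expansion}(i) to show that $\Phi_n(\cA)\ra q_+\Phi_n(\cB)$ is an isomorphism in $\cC(X^{(n)}\times B)$ for $n\leq N$. As $q_+$ commutes with base change, both sides vanish on the locus of non-reduced cycles. By localisation and transfers, we can therefore pull back to $\Conf_n\times B$, where the morphism becomes $\bar\cA^{\boxtimes n}\ra q_+(\bar\cB^{\boxtimes n})$.

Over $\Conf_n\times B$, the map $q$ factors as
\[ \Conf_n\times V\stackrel{\ev_n}{\lra}\bigoplus_{i=1}^nx_i^*J\stackrel{p_n}{\lra}\Conf_n\times B. \]
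We have $\bar\cB^{\boxtimes n}=\ev_n^*(\bar\cK^{\boxtimes n})$, and $\bar\cA^{\boxtimes n}\simeq p_{n+}(\bar\cK^{\boxtimes n})$ by the K\"unneth formula. Our morphism is obtained by applying $p_{n+}$ to the unit $\bar\cK^{\boxtimes n}\ra\ev_{n+}\ev_n^*\bar\cK^{\boxtimes n}$. Since $V$ is $N$-spanning, $\ev_n$ is a surjection of vector bundles, and thus an affine bundle. So this unit is an isomorphism by homotopy invariance.
\end{proof}

The second lemma bounds the error term. It includes sections which meet $T$ in a subset of positive dimension.

\begin{lemma}\label{lemma tail}
The morphism $b_+\psi_{N-1}$ is an $eN$-equivalence.
\end{lemma}
\begin{proof}
Write $E_n:=E_n(\cB)$, let $v:V\ra\Spec k$ be the structure map and let $i$ be the inclusion of $V-U$. By localisation, we must show that $v_+i_!i^*E_{N-1}$ lies in $\DM_{-eN}$.

The map $Z\ra V-U$ is surjective. Over the generic point of any integral subscheme of $V-U$, it has a section after a finite field extension, which is a separable extension followed by a purely inseparable one. By spreading out and noetherian induction, we find a finite stratification of $V-U$ such that, for each stratum $S$, there is a map $S'\ra S$ which lifts to $Z$ and is a composite of a finite universal homeomorphism and a finite \'etale surjection. Let $f:S'\ra V$ be the resulting quasi-finite map. By localisation and transfers, it suffices to prove that $v_+f_!f^*E_{N-1}\in\DM_{-eN}$.

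The lift $S'\ra Z$ gives a section of $X\times S'\ra S'$ along which the pullback of $\cB$ vanishes. By Proposition~\ref{prop expansion}(iii), the map $f^*E_{N-1}\ra f^*E_N$ is zero, and so $f^*E_{N-1}[1]$ is a direct summand of $f^*\gr_NE$. Let $Z^{[N]}:=\ev_N^{-1}(T^{[N]})\subset\Conf_N\times V$. By Proposition~\ref{prop expansion}(ii), the motive $v_+f_!f^*E_{N-1}[1]$ is a direct summand of
\[ v_+f_!f^*c_!(\bar\cB^{\boxtimes N})\simeq M^c(Z^{[N]}\times_VS')\{-\dim V\}[N]. \]
The map $\ev_N$ is an affine bundle of rank $\rk V-Nr$, so \eqref{eq dim} gives $\dim Z^{[N]}\leq\dim V-eN$. As $f$ is quasi-finite, the displayed motive lies in $\DM_{-eN}$.
\end{proof}

\section{The motive of the stack of maps to a quotient}\label{sec maps}

Throughout this section, $W$ is a representation of $G=\prod_{a=1}^s\GL_{n_a}$, the subset $W^\circ\subset W$ is open and invariant, and $\cY=[W^\circ/G]$. For a $G$-torsor $P$, we write $W_P^\circ\subset W_P$ for the associated bundles. A map to $\cY$ is a $G$-torsor $P$ together with a section of $W_P^\circ$.

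\subsection{Maps with prescribed underlying bundles}

We begin with a statement for a source $X$ of any dimension.

\begin{prop}\label{prop relative}
Suppose that $W-W^\circ$ has codimension at least $\dim X+e$, where $e\geq1$. Let $P$ be a $G$-torsor on $X\times B$, with $B$ smooth of pure dimension. Assume that $W_P$ has no higher cohomology on the fibres over $B$ and that the vector bundle $V:=\pi_*W_P$ is $N$-spanning. If $U\subset V$ is the scheme of sections of $W^\circ_P$, then the comparison morphisms induce an $eN$-equivalence
\[ \Big(\int_Xh(\cY)\Big)\otimes_{\int_Xh(BG)}h(B)\lra h(U). \]
\end{prop}
\begin{proof}
We have $W_P^\circ=\cY\times_{BG}(X\times B)$. Omitting pullbacks from $\DM(k)$ from the notation, we obtain a morphism
\[ h(\cY)\otimes_{h(BG)}\one\lra h_{X\times B}(W_P^\circ) \]
of algebras in $\cC(X\times B)$. The torsor $P$ is Zariski locally trivial. On an open set where it is trivial, this morphism is the pullback of the isomorphism of Lemma~\ref{lemma BG}(ii) for $Q=W^\circ$. Hence it is an isomorphism. As $\int_X$ preserves pushouts and commutes with base change, we get
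\[ \int_Xh_{X\times B}(W_P^\circ)\simeq\Big(\int_Xh(\cY)\Big)\otimes_{\int_Xh(BG)}\one\quad\text{in }\cC(B). \]
The functor $b_+$ is continuous and satisfies the projection formula. Applying it termwise to the bar construction replaces $\one$ by $h(B)$ on the right hand side. We conclude by Theorem~\ref{thm product} with $J=W_P$ and $T=W_P-W_P^\circ$.
\end{proof}

\subsection{Matrix divisors}

From now on, $X=C$ is a curve of genus $g$. We fix a Chow--K\"unneth decomposition $h(C)=\QQ\oplus h^1\oplus\QQ\{-1\}$. By Lemma~\ref{lemma BG}(i) and \eqref{eq free}, we have
\begin{equation}\label{eq AB}
A:=\int_Ch(BG)\simeq\Sym\Big(\bigoplus_{a=1}^s\bigoplus_{i=1}^{n_a}M(C)\{-i\}\Big),
\end{equation}
where $M(C)\{-i\}\simeq\QQ\{1-i\}\oplus h^1\{1-i\}\oplus\QQ\{-i\}$. The summands $\QQ$ for $i=1$, which come from the fundamental class of $C$, define a morphism $\QQ[z_1,\dots,z_s]\ra A$.

\begin{defn}\label{def beta}
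For an $A$-algebra $\cE$ and $\beta=(d_1,\dots,d_s)\in\ZZ^s$, we put $\cE_\beta:=\cE\otimes_{\QQ[z_1,\dots,z_s]}\QQ$, where $z_a$ maps to $d_a\in\QQ$.
\end{defn}

If a smooth stack $\fX$ parametrises maps $C\ra\cY$ of degree $\beta$, then the comparison morphism sends $z_a$ to the degree $d_a$. Motivic cohomology of weight zero vanishes in negative degrees, so the comparison morphism factors uniquely through $(\int_Ch(\cY))_\beta$.

Fix an effective divisor $D>0$ on $C$. Let $\Div_{n,d}(lD)$ be the smooth projective variety of matrix divisors, that is, of rank $n$, degree $d$ subsheaves of $\cO_C(lD)^{\oplus n}$. We use the following facts from \cite{BGL} and \cite[Theorems 3.2 and 3.5 and their proofs, Corollary 3.7]{HPL}.
\begin{enumerate}[label={\upshape(D\arabic*)}]
\item\label{D1} There are open substacks $\Bun_{n,d}^{\leq\mu_l}$ exhausting $\Bun_{n,d}$ whose preimages in $\Div_{n,d}(lD)$ are open in the vector bundles over $\Bun_{n,d}^{\leq\mu_l}$ with fibres $\Hom(E,\cO_C(lD)^{\oplus n})$. The complements of these preimages, both in the vector bundles and in $\Div_{n,d}(lD)$, have codimensions tending to infinity with $l$.
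\item\label{D2} The motive $h(\Div_{n,d}(lD))$ is a direct sum of motives $h(C^{(m_1)}\times\cdots\times C^{(m_n)})\{-c\}$ with $c\geq0$.
\end{enumerate}
Put $\Div_\beta(l):=\prod_a\Div_{n_a,d_a}(lD)$. We need the formula of \cite{HPL2} in the following multiplicative form, which we obtain from its cohomological version by Kimura's nilpotence theorem.

\begin{prop}\label{prop div}
For every $N$, the comparison morphism $A_\beta\ra h(\Div_\beta(l))$ is an $N$-equivalence for $l\gg0$.
\end{prop}
\begin{proof}
Both sides are tensor products over $a$ of objects of $\DM_0$, so we can assume that $G=\GL_n$. Call a Chow motive \emph{elementary of degree $i$} if it has the form
\[ \Sym^{a_1}h^1\otimes\cdots\otimes\Sym^{a_n}h^1\{-c\}\quad\text{with }c\geq0\text{ and }a_1+\cdots+a_n+2c=i. \]
Such a motive $F$ is finite dimensional in the sense of \cite{Kimura}, has cohomology only in degree $i$, and satisfies $F\simeq F^\vee\{-i\}$. Since $\Sym^ah^1=0$ for $a>2g$, it lies in $\DM_{-N}$ if $i>w:=2gn+2N$.

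By \eqref{eq AB}, \ref{D2} and the isomorphisms $h(C^{(m)})\simeq\Sym^mh(C)$, we can write $A_\beta=\bigoplus_iA^i$ and $h(\Div_\beta(l))=\bigoplus_iH^i$, where $A^i$ and $H^i$ are finite sums of elementary motives of degree $i$. It is thus enough to prove that the induced morphism of Chow motives
\[ f:\bigoplus_{i\leq w}A^i\lra\bigoplus_{i\leq w}H^i \]
is an isomorphism for $l\gg0$.

In $\ell$-adic cohomology, the generators of $A_\beta$ map to the K\"unneth components of positive degree of the Chern classes of the universal bundle. These classes freely generate the cohomology of $\Bun_{n,d}$ over $\bar k$ \cite{AB,HS}. By \ref{D1}, the cohomology of $\Div_\beta(l)$ agrees with that of $\Bun_{n,d}$ in degrees at most $w$ for $l\gg0$. Hence $f$ is bijective on cohomology, and so are its diagonal components $f_i:A^i\ra H^i$.

Using the self-dualities, we regard the transpose $f_i^t$ as a morphism $H^i\ra A^i$. The endomorphisms $f_i^tf_i$ and $f_if_i^t$ are bijective on cohomology and have rational characteristic polynomials, so they are invertible modulo homological equivalence by the Cayley--Hamilton theorem. A homologically trivial endomorphism of a finite dimensional motive is nilpotent \cite[Proposition 7.5]{Kimura}. Therefore both endomorphisms are invertible, and so is $f_i$. Finally, $(\bigoplus_if_i)^{-1}f-\mathrm{id}$ is homologically trivial, hence nilpotent, and thus $f$ is invertible.
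\end{proof}

\subsection{A formula for the motive}

Let $n=\max_an_a$, and let $\fB_\beta^t\subset\prod_a\Bun_{n_a,d_a}$ be the open substack on which $\mu_{\max}(E_a)-\mu_{\min}(E_a)\leq t$ for all $a$. It parametrises a bounded family, so it is the quotient of a smooth scheme by a product of general linear groups. If $W=0$, we put $m(\beta)=\infty$.

\begin{lemma}\label{lemma slopes}\
\begin{enumerate}[label={\upshape(\roman*)}]
\item The complement of $\fB_\beta^t$ has codimension at least $t-n^2$.
\item There is a constant $\gamma$, depending only on $G$, $W$ and $g$, with the following property. If $t\geq1$ and $m(\beta)\geq\gamma t$, then $H^1(W_P(-D'))=0$ for every geometric point $P$ of $\fB_\beta^t$ and every effective divisor $D'$ of degree at most $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
A Harder--Narasimhan stratum with ranks $r_i$ and decreasing slopes $\mu_i$ has codimension $\sum_{i<j}r_ir_j(\mu_i-\mu_j+g-1)$, which is at least $\mu_{\max}-\mu_{\min}-n^2$. This proves (i).

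For (ii), suppose that all Harder--Narasimhan slopes of a bundle $E$ lie in $[\mu-\epsilon,\mu+\epsilon]$. By Riemann--Roch, $E$ has a line subbundle $L$ with $\mu-\epsilon-g\leq\deg L\leq\mu+\epsilon$. By considering preimages in $E$ of subbundles of $E/L$, we see that the slopes of $E/L$ lie in $[\mu-\epsilon,\mu+3\epsilon+g]$. By induction on the rank, each $E_a$ has a full flag whose subquotients have degrees within $\gamma_1t$ of $d_a/n_a$, where $\gamma_1$ depends only on $n$ and $g$. These flags reduce $P$ to a Borel subgroup of $G$, and this subgroup preserves a full flag in $W$. Hence $W_P$ is a successive extension of line bundles of degree at least $m(\beta)-\gamma_2t$, where $\gamma_2$ depends only on $\gamma_1$ and the weights of $W$. We can take $\gamma=\gamma_2+2g+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro maps}]
Take $\gamma$ as in Lemma~\ref{lemma slopes}, and put $N:=t-n^2$, $\fM:=\Map_\beta^{\leq t}(C,\cY)$ and $\cE:=\int_Ch(\cY)$. By Lemma~\ref{lemma slopes}(ii), the spaces $H^0(W_P)$ form an $N$-spanning vector bundle over the smooth irreducible stack $\fB_\beta^t$, and $\fM$ is open in this vector bundle. It is non-empty, since the sections which meet $W_P-W_P^\circ$ have positive codimension. Thus $\fM$ is smooth and irreducible.

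For $l\gg0$, let $B\subset\Div_\beta(l)$ be the preimage of $\fB_\beta^t$ and let $U:=\fM\times_{\fB_\beta^t}B$. The comparison morphisms form a commutative square
\[
\begin{array}{ccc}
\cE_\beta&\lra&h(\fM)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\cE_\beta\otimes_{A_\beta}h(B)&\lra&h(U).
\end{array}
\]
It suffices to show that the bottom, right and left maps are $N$-equivalences for $l\gg0$.

For the bottom map, this is Proposition~\ref{prop relative} with $e=1$, as $\cE_\beta\otimes_{A_\beta}h(B)\simeq\cE\otimes_Ah(B)$.

For the right map, recall that $B$ is the locus of tuples of injective maps in the vector bundle over $\fB_\beta^t$ with fibres $\prod_a\Hom(E_a,\cO_C(lD)^{\oplus n_a})$. By boundedness, for $l\gg0$ the values of such maps at $N$ distinct points can be prescribed arbitrarily. A non-injective map has zero determinant at all of these points, so the complement of $B$ has codimension at least $N$ in every fibre. Hence $U$ is open in a vector bundle over $\fM$ with complement of codimension at least $N$, and we apply homotopy invariance and Lemma~\ref{lemma codim}.

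For the left map, \ref{D1} and Lemma~\ref{lemma slopes}(i) show that the complement of $B$ in $\Div_\beta(l)$ has codimension at least $N$ for $l\gg0$. By Proposition~\ref{prop div}, the cone $F$ of $A_\beta\ra h(B)$ lies in $\DM_{-N}$. The cone of the left map is $\cE_\beta\otimes_{A_\beta}F$, which is a colimit of the motives $\cE_\beta\otimes A_\beta^{\otimes j}\otimes F$. We have $A_\beta\in\DM_0$, so it remains to check that $\cE_\beta\in\DM_0$. By Lemma~\ref{lemma codim}, the map $h(BG)\simeq h([W/G])\ra h(\cY)$ is a $2$-equivalence. By Lemma~\ref{lemma BG}(i), it follows that $\overline{h(\cY)}\in\DM_{-1}$. By Proposition~\ref{prop expansion}, the algebra $\cE$ has a filtration whose graded pieces are direct summands of
\begin{equation}\label{eq pieces}
M^c(\Conf_j)\otimes\overline{h(\cY)}^{\otimes j}\in\DM_0.
\end{equation}
Thus $\cE\in\DM_0$. The same holds for $\cE_\beta$, which is a finite extension of shifts of $\cE$.
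\end{proof}

\section{Consequences and comparisons with previous results}\label{sec conseq}

\subsection{Smooth hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{intro bertini}]
Let $J$ be the bundle of first order jets of $L^d$, which has rank $r=\dim X+1$, and let $T$ be its zero section, so that $e=1$. Taking jets embeds $V=H^0(X,L^d)$ in $H^0(X,J)$, and $U_d$ is the locus of sections which avoid $T$.

We claim that $V$ is $N$-spanning for $N=\lfloor\frac{d+1}{2}\rfloor$. Given distinct geometric points $x_1,\dots,x_N$ and an index $i$, choose for each $j\neq i$ a section $s_j$ of $L$ which vanishes at $x_j$ and not at $x_i$. The products of $\prod_{j\neq i}s_j^2$ with sections of $L^{d-2N+2}$ have zero jet at the points $x_j$ with $j\neq i$. They realise every jet at $x_i$, because $L^{d-2N+2}$ is very ample. This proves the claim.

By localisation and homotopy invariance, there is a distinguished triangle
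\[ \one\{-r\}\ra\one\ra h_X(J-T)\stackrel{+}{\ra} \]
in $\cC(X)$. The first map is an element of $\CH^r(X)_\QQ=0$, and so $h_X(J-T)\simeq\one\oplus\one\{-r\}[1]$. The higher symmetric powers of $\one\{-r\}[1]$ vanish, so the induced morphism of algebras $\Sym(\one\{-r\}[1])\ra h_X(J-T)$ is an isomorphism. By \eqref{eq free} and Poincar\'e duality,
\[ \int_Xh_X(J-T)\simeq\Sym\big(M(X)\{-r\}[1]\big)\simeq\Sym\big(h(X)(-1)[-1]\big)\simeq\bigoplus_{n\geq0}h(X^n)^{\sgn}(-n)[-n]. \]
The first statement now follows from Theorem~\ref{intro product}. For the second, we apply the functor $\Hom(\QQ(-j)[i-2j],-)$ with $j<N$.
\end{proof}

\subsection{Examples of targets}\label{sec targets}

The motives $M^c(\Conf_j)$ of configuration spaces of $C$ are built from motives of powers of $C$. So if $h(\cY)$ is a mixed Tate motive, then \eqref{eq pieces} shows that $(\int_Ch(\cY))_\beta$ lies in the localising tensor subcategory generated by $M(C)$ and its Tate twists. This is the analogue of \cite[Theorem 1.2]{HPL}. Below, we write $Z(C,\QQ\{i\})=\Sym(M(C)\{i\})$ for the motivic zeta function.

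\begin{ex}[Vector bundles]
For $W=0$ and $G=\GL_n$, Theorem~\ref{intro maps} applies to all $t>n^2$. The limit over $t$ of the cones is zero by \cite[Lemma 8.3]{Totaro}. We obtain
\[ h(\Bun_{n,d})\simeq A_d\simeq h(\Jac C)\otimes h(B\GG_m)\otimes\bigotimes_{i=2}^nZ(C,\QQ\{-i\}), \]
which is the dual of the formula of \cite{HPL2}. No rational point on $C$ is needed.
\end{ex}

\begin{ex}[Grassmannians]
Let $r>n$, let $W=\Hom(k^r,k^n)$ and let $W^\circ$ be the set of surjections. Then $\cY$ is a Grassmannian and $m(d)=d/n$. Its Chow ring is the quotient of $\CH^*(B\GL_n)_\QQ$ by a regular sequence in degrees $r-n+1,\dots,r$. Both motives are sums of Tate motives, so $h(\cY)\simeq h(B\GL_n)\otimes_{\Sym F}\QQ$ with $F=\bigoplus_{i=r-n+1}^r\QQ\{-i\}$. Hence the motive of the space of maps of large degree $d$ is approximated by
\[ \Big(\int_Ch(\cY)\Big)_d\simeq h(\Bun_{n,d})\otimes_{R}\QQ,\qquad R=\bigotimes_{i=r-n+1}^rZ(C,\QQ\{-i\}). \]
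This relative tensor product plays the role of a quotient of zeta values.
\end{ex}

\begin{ex}[Toric targets and quiver moduli]
If $G$ is a torus, then the condition on slopes is empty, and Theorem~\ref{intro maps} describes the whole stack of maps of degree $\beta$. This applies to split smooth projective toric varieties and to weighted projective stacks of positive dimension.

Next, let $W$ be the space of representations of dimension $(n_a)$ of an acyclic quiver, and let $W^\circ$ be the semistable locus for a stability parameter whose unstable locus has codimension at least $2$. Then $m(\beta)$ is the minimum of $d_{a'}/n_{a'}-d_a/n_a$ over the arrows $a\ra a'$. When the stability parameter is coprime for $(n_a)$, the stack $\cY$ is the product of $B\GG_m$ with the smooth projective quiver moduli space.
\end{ex}

\subsection{Comparison with previous results}

The motive $\Sym(M(X)\{-r\}[1])$ in the proof of Theorem~\ref{intro bertini} has the same formal Euler characteristic as $Z(X,\QQ\{-r\})^{-1}$, with $r=\dim X+1$. This is the inverse zeta value of \cite{Poonen,VW}. Its summands $h(X^n)^{\sgn}(-n)[-n]$ realise to the weight graded pieces of the stable cohomology found in \cite{Aumonier,DH}. For $X=\PP^m$, it is the motive $h(\GL_{m+1})$, as in \cite{Tommasi}.

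For a general subset $T$, Proposition~\ref{prop expansion} is the counterpart of the expansion, over reduced zero-cycles, of the product of local densities
\[ \prod_{x\in X}\Big(1-\frac{|T_x(k(x))|}{|J_x(k(x))|}\Big) \]
over a finite field, whose analogue in the Grothendieck ring is studied in \cite{BH}. Over the complex numbers, Aumonier \cite{Aumonier} compares $U$ with a space of continuous sections, and Haefliger \cite{Haefliger} gave rational models for section spaces of nilpotent fibrations. The algebra $\int_Xh_X(J-T)$ takes the place of such a model in $\DM(k)$, in the same way that the algebra $A$ of \eqref{eq AB} takes the place of the cohomology of the classifying space of the gauge group in \cite{AB}.

\end{document}
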